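\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{mathpazo}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue,linktoc=page]{hyperref}

\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Automatic continuity for the pseudo-arc]{Automatic continuity for the homeomorphism group of the pseudo-arc}
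\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homeomorphism group of the pseudo-arc is a Polish group for the topology of uniform convergence. We prove that it has the Steinhaus property. In particular, any homomorphism from this group to a separable topological group is continuous, and the group has no proper subgroup of countable index.

Homeomorphisms of the pseudo-arc cannot in general be cut into pieces with small supports, so the methods known for manifolds and dendrites do not apply. We replace disjoint supports by commuting finite groups. This relies on a general criterion for the Steinhaus property and on an averaging procedure that turns approximate actions of a finite group on the pseudo-arc into true ones.
\end{abstract}
\maketitle

\section{Introduction}

A continuum is \emph{chainable} if it admits continuous maps to $[0,1]$ with arbitrarily small fibers. It is \emph{hereditarily indecomposable} if any two of its subcontinua are disjoint or nested. Bing proved that there is exactly one non-degenerate continuum with both properties, the \emph{pseudo-arc} $P$. It is homogeneous, and it is the typical continuum of the plane in the sense of Baire category \cite{Bing48,Bing51}. We denote by $G$ its homeomorphism group, with the Polish topology of uniform convergence. The purpose of this paper is to show that this topology is dictated by the group law in a very strong sense.

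\subsection{Automatic continuity}
A Polish group has the \emph{automatic continuity property} if all its homomorphisms to separable topological groups are continuous. Rosendal and Solecki isolated a sufficient condition \cite[Proposition 2]{RS}.

\begin{defn}
A subset $W$ of a group is \emph{$\sigma$-syndetic} if countably many left translates of $W$ cover the group. A topological group has the \emph{Steinhaus property}, with exponent $n$, if $W^n$ is a neighborhood of the identity for every symmetric $\sigma$-syndetic subset $W$.
\end{defn}

Automatic continuity is known for groups with ample generics \cite{KR} and for the isometry group of the Urysohn space \cite{Sabok}. Among homeomorphism groups, it was proved for the Cantor space, the line and the circle by Rosendal and Solecki \cite{RS}, for compact surfaces by Rosendal \cite{Ros}, for compact manifolds by Mann \cite{Mann} and for the universal Wa\.zewski dendrite by Duchesne \cite{Duc}. We refer to \cite{RSu} for a recent account. To our knowledge, the case of the pseudo-arc was open.

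\begin{thm}\label{main}
The homeomorphism group $G$ of the pseudo-arc has the Steinhaus property.
\end{thm}

\begin{cor}\label{ac}
The group $G$ has the automatic continuity property. In particular, every action of $G$ by homeomorphisms on a compact metrizable space is continuous.
\end{cor}

Lewis proved that $G$ is generated by any neighborhood of the identity \cite{Lewis84}. So Theorem~\ref{main} also has purely algebraic consequences.

\begin{cor}\label{index}
The group $G$ has no proper subgroup of countable index. It is perfect, and all its actions on countable sets, or by homeomorphisms on the Cantor space, are trivial.
\end{cor}

\subsection{Absence of fragmentation}
The proofs for manifolds and dendrites start by writing a small homeomorphism as a product of homeomorphisms supported on pieces of the space. This is impossible here. The \emph{composant} of a point is the union of the proper subcontinua that contain it. The composants of $P$ form a partition into dense meager subsets. Hence a homeomorphism that is the identity on some non-empty open set preserves every composant, and such homeomorphisms generate a meager subgroup of $G$.

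What is really needed from disjoint supports is a supply of commuting subgroups. We shall find them among finite subgroups of $G$.

\subsection{Commuting finite groups}
Following \cite{MT}, a continuous map between Polish spaces is \emph{category-preserving} if the image of every non-empty open set is somewhere dense. Equivalently, images of non-meager sets are non-meager. For a Polish group $H$, finite groups $\Gamma$ and $F$, an element $c\in F$ and an integer $k\geq1$, let us consider the map
\[
\begin{array}{rcl}
\Psi\colon \Hom(\Gamma\times F,H)^k&\longrightarrow&\Hom(\Gamma,H)^k\times H\\[2pt]
(\rho_1,\dots,\rho_k)&\longmapsto&\big((\rho_1|_\Gamma,\dots,\rho_k|_\Gamma),\ \rho_k(c)\cdots\rho_1(c)\big).
\end{array}
\]
Our first ingredient is a general criterion. It involves neither supports nor comeager conjugacy classes.

\begin{thm}\label{criterion}
Let $H$ be a Polish group, let $F$ be a finite group and let $c\in F$ be a non-trivial commutator. Assume that there is $k$ such that $\Psi$ is category-preserving for $\Gamma=F^n$, for every $n\geq0$. Then $H$ has the Steinhaus property with exponent $16k$.
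\end{thm}

Fix a point $p\in P$. The next theorem is the core of the paper.

\begin{thm}\label{density}
Let $H\leq G$ be the group of homeomorphisms that preserve each subcontinuum containing $p$. There is an integer $k$ such that $\Psi$ is category-preserving for all finite groups $\Gamma,F$ and all $c\in F\setminus\{1\}$.
\end{thm}

To prove it, we must realize a prescribed small perturbation of the product $\rho_k(c)\cdots\rho_1(c)$ without destroying the relations of $\Gamma\times F$. We first allow these relations to hold only approximately. Half of the factors can then absorb the error made by any one of the others (Sections~\ref{sec:moves} and~\ref{sec:density}). Then we average these approximate solutions into an exact one (Section~\ref{sec:finite}). The average is a walk in a finite tree that follows the pattern of Zimin words \cite{Zimin}.

\begin{rem}
Several ideas come from earlier work. The use of commutators and almost disjoint sets goes back to \cite{DNT}, and the inductive choice of bad elements is modeled on \cite{HHLS,KR}. Finite groups acting on chainable continua were constructed by Lewis \cite{Lewis83,Lewis85}. In Section~\ref{sec:moves}, the general position argument is that of the mountain climbing theorem \cite{Whi}, and the passage through an auxiliary independent map is inspired by \cite{TZ}.
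\end{rem}

\setcounter{tocdepth}{1}
\tableofcontents

\section{The pseudo-arc and its homeomorphism group}

\subsection{Classical results}
We realize $P$ in $\RR^2$ with $p$ at the origin. All maps are continuous, composition is written as a product and $\|\cdot\|$ is the supremum norm. The metric $\|g-h\|$ on $G$ is right-invariant. The stabilizer of $x\in P$ is $G_x$. We use the following results.

\begin{enumerate}[label=(P\arabic*)]
\item\label{bing} (Bing \cite{Bing48,Bing51,Bing51b}.) Every non-degenerate hereditarily indecomposable chainable continuum, in particular every non-degenerate subcontinuum of $P$, is homeomorphic to $P$. The group $G$ is transitive on $P$ and on ordered pairs of points in distinct composants. There are surjections $P\to[0,1]$ with arbitrarily small fibers that send $p$ to $0$.
\item\label{effros} (Effros \cite{Effros}.) For a continuous transitive action of a Polish group on a Polish space, the orbit maps are open.
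\item\label{IS} (Irwin--Solecki \cite[Theorem 4.4]{IS}.) For any surjections $f,f'\colon P\to[0,1]$ and any $\eps>0$, there is $g\in G$ with $\|fg-f'\|<\eps$.
\item\label{line} (Rosendal--Solecki \cite{RS}.) The group $\Homeo_+([0,1])\simeq\Homeo_+(\RR)$ has the Steinhaus property.
\end{enumerate}

We also use the Kuratowski--Ulam theorem, the Baire property of analytic sets and Pettis' theorem: if a non-meager subset $A$ of a Polish group has the Baire property then $A^{-1}A$ is a neighborhood of the identity \cite{Kechris}. For basic continuum theory, see \cite{Nadler}.

\subsection{Pointed maps}
The base point of $P$ is $p$, and that of $[0,1]$ or $\RR^n$ is $0$. A map is \emph{pointed} if it preserves base points. A \emph{coordinate} is a surjection $\sigma\colon P\to[0,1]$ with $\sigma^{-1}(0)=\{p\}$. It is \emph{$\eps$-fine} if its fibers have diameter less than $\eps$. In that case, by compactness, $|x-y|<\eps$ as soon as $|\sigma x-\sigma y|$ is small enough. There are arbitrarily fine coordinates: take $f$ as in \ref{bing} and consider $x\mapsto\max(f(x),\delta|x|)$ for a small $\delta>0$. Hence the symmetric open sets
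\[B(\pi,r)=\{g\in G_p,\ \|\pi g-\pi\|<r\},\]
where $\pi$ is a coordinate and $r>0$, form a basis of neighborhoods of the identity in $G_p$.

We often approximate maps by paths. If $\psi\colon P\to\RR^n$ is pointed and $\delta>0$, then for every sufficiently fine coordinate $\sigma$ there is a pointed piecewise affine path $\overline\psi\colon[0,1]\to\RR^n$ with $\|\overline\psi\sigma-\psi\|<\delta$. It suffices to interpolate values of $\psi$ taken on the fibers over a fine subdivision of $[0,1]$.

Let $\cK$ be the set of subcontinua that contain $p$. It is totally ordered by inclusion and, for the Hausdorff distance, it is an arc from $\{p\}$ to $P$. The image of a pointed map $a\colon P\to P$ belongs to $\cK$. So, for $K\in\cK$ and a coordinate $\sigma$,
\begin{equation}\label{level}
\max\sigma a<\max\nolimits_K\sigma\ \implies\ a(P)\subseteq K.
\end{equation}

\begin{lem}\label{lift}
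Let $\sigma,\alpha\colon P\to[0,\infty)$ be pointed maps with $\max\alpha\leq\max\sigma$ and let $\eps>0$. There is a pointed map $a\colon P\to P$ with $\|\sigma a-\alpha\|<\eps$. If the two maxima are equal and positive, one can take $a\in G_p$.
\end{lem}

\begin{proof}
Assume first that the maxima are equal and positive, say equal to $1$. Let $\pi$ be a coordinate. By \ref{IS}, $\alpha$ is a uniform limit of maps $\pi g_n$ with $g_n\in G$. Since $\pi(g_np)\to0$, we have $g_np\to p$, and \ref{effros} gives $v_n\to\id$ with $v_ng_n\in G_p$. So there is $g\in G_p$ with $\|\pi g-\alpha\|<\eps/2$. Similarly there is $g'\in G_p$ with $\|\pi g'-\sigma\|<\eps/2$, and we take $a=g'^{-1}g$.

If $\alpha=0$, take $a$ constant. In the remaining case, choose $K\in\cK$ with $\max_K\sigma=\max\alpha$. By \ref{bing} there is a pointed homeomorphism $j\colon P\to K$, and the first case applies to $\sigma j$ and $\alpha$.
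\end{proof}

\begin{lem}\label{realize}
For every $\eps>0$ there is $\delta>0$ with the following property. If the image of a pointed map $\zeta\colon P\to\RR^2$ is at Hausdorff distance at most $\delta$ from $P$, then $\|g-\zeta\|<\eps$ for some $g\in G_p$.
\end{lem}

\begin{proof}
Choose a coordinate $\pi$ and $\kappa\in(0,1)$ such that $|\pi x-\pi y|\leq3\kappa$ implies $|x-y|<\eps/2$ for $x,y\in P$. Extend $\pi$ to a map $\RR^2\to[0,1]$. Choose $\delta<\eps/2$ such that $|\pi z-\pi x|<\kappa$ whenever $x\in P$ and $|z-x|\leq\delta$. Then $\max\pi\zeta>1-\kappa$. Lemma~\ref{lift}, applied to $\pi\zeta$ divided by its maximum, gives $g\in G_p$ with $\|\pi g-\pi\zeta\|<2\kappa$. For $y\in P$, pick $x\in P$ with $|x-\zeta y|\leq\delta$. Then $|\pi gy-\pi x|<3\kappa$ and thus $|gy-\zeta y|<\eps$.
\end{proof}

\subsection{The action on subcontinua}
The group $G_p$ acts continuously on the arc $\cK$. The kernel of this action is the group $H$ of Theorem~\ref{density}. Since $\Homeo_+(\cK)$ is torsion-free, every finite subgroup of $G_p$ lies in $H$.

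\begin{prop}\label{onto}
The homomorphism $G_p\to\Homeo_+(\cK)$ is surjective.
\end{prop}

\begin{proof}
It suffices to show that it is category-preserving. Indeed, its image is then a non-meager analytic subgroup, hence an open subgroup of a connected group.

Let $\eps>0$. Choose a coordinate $\pi$ and $\kappa>0$ such that $|\pi x-\pi y|\leq2\kappa$ implies $|x-y|<\eps$. The elements $\theta\in\Homeo_+(\cK)$ such that $|\max_K\pi-\max_{\theta K}\pi|<\kappa$ for all $K$ form a neighborhood of the identity. We show that any such $\theta$ is a limit of images of elements $2\eps$-close to the identity.

For $K\neq\{p\}$, Lemma~\ref{lift} gives pointed homeomorphisms $a_K\colon P\to K$ and $b_K\colon P\to\theta K$ such that $\pi a_K$ and $\pi b_K$, divided by their maxima, are $\kappa$-close. Hence $\|a_K-b_K\|<\eps$. Let $\delta\in(0,\eps/4)$. Choose $\{p\}=K_0\subset\dots\subset K_n=P$ in $\cK$ such that consecutive terms are $\delta$-close, as well as their images under $\theta$. Choose a coordinate $\sigma$ and pointed paths $\gamma_j$ in $\RR^2\times\RR^2$ such that $\gamma_j\sigma$ is $\delta$-close to $(a_{K_j},b_{K_j})$. Let $\gamma$ be the path that runs through $\gamma_1$ and back, then through $\gamma_2$ and back, and so on. If the approximations are good enough, Lemma~\ref{realize} gives $g,g'\in G_p$ such that $(g,g')$ is $\delta$-close to $\gamma\sigma$.

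We have $\|g'g^{-1}-\id\|=\|g'-g\|<\eps+4\delta<2\eps$. For $L\in\cK$, the interval $\sigma(L)$ starts at $0$ and ends during the $j$-th loop of $\gamma$, for some $j$. Then $gL$ is $3\delta$-close to $K_j$ and $g'L$ is $3\delta$-close to $\theta K_j$. So the image of $g'g^{-1}$ tends to $\theta$ as $\delta\to0$.
\end{proof}

\section{Automatic continuity}

In this section we prove Theorem~\ref{criterion} and we deduce the main results from Theorem~\ref{density}.

\subsection{A criterion for the Steinhaus property}
Let $c=[a,b]\neq1$ in a finite group $F$. We denote by $c_n\in F^\NN$ the element with $n$-th entry $c$ and all other entries trivial.

\begin{lem}\label{commutator}
Let $W$ be a symmetric $\sigma$-syndetic subset of a group and let $\rho$ be a homomorphism from $F^\NN$ to this group. Then $\rho(c_n)\in W^8$ for all but finitely many $n$.
\end{lem}

\begin{proof}
Set $A=\rho^{-1}(W^2)$. Let $I\subseteq\NN$ be infinite and let $x\in\{a,b\}$. We claim that, for all but finitely many $n\in I$, the set $A$ contains an element supported on $I\cap[n,\infty)$ whose $n$-th entry is $x$. Otherwise, let $J$ be the infinite set of exceptions. Among the uncountably many elements supported on $J$ with entries in $\{1,x\}$, two distinct ones $u,v$ are sent to the same translate of $W$. Both $u^{-1}v$ and $v^{-1}u$ lie in $A$, and the first non-trivial entry of one of them is $x$. This is a contradiction.

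Assume now that $N=\{n,\ \rho(c_n)\notin W^8\}$ is infinite. Identify $N$ with the rooted binary tree, in such a way that descendants are larger integers. For each branch $I$, the claim holds for both $a$ and $b$ beyond some integer $n_I$. Uncountably many branches have the same $n_I$, so two of them, $I$ and $I'$, have a last common vertex $n>n_I=n_{I'}$. Take $u\in A$ supported on $I\cap[n,\infty)$ with $n$-th entry $a$, and $v\in A$ supported on $I'\cap[n,\infty)$ with $n$-th entry $b$. The supports meet only at $n$. So $c_n=[u,v]$ and $\rho(c_n)\in W^8$, a contradiction.
\end{proof}

The next lemma is a variant of \cite[Appendix A]{MT}.

\begin{lem}\label{fibers}
Let $X,Y,Z$ be Polish spaces, let $(R,\Pi)\colon X\to Y\times Z$ be category-preserving and let $C\subseteq X$ be comeager. For comeagerly many $y\in Y$, the set $C\cap X_y$ is comeager in the fiber $X_y=R^{-1}(y)$ and the restriction of $\Pi$ to $X_y$ is category-preserving.
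\end{lem}

\begin{proof}
Let $O\subseteq X$ be open and let $D\subseteq X$ be open and dense. Let $Y'$ be the set of $y$ such that $\Pi(O\cap D\cap X_y)$ is non-meager. Since $(R,\Pi)(O\cap D)$ is analytic, $Y'$ has the Baire property by the Kuratowski--Ulam theorem. We claim that $R(O)\setminus Y'$ is meager. Otherwise it is comeager in some non-empty open set $U$. Then $O\cap D\cap R^{-1}(U)$ is open and non-empty, so its image under $(R,\Pi)$ is non-meager. By Kuratowski--Ulam again, $Y'\cap U$ is non-meager, which is absurd.

To conclude, let $O$ range over a countable basis and $D$ over countably many dense open sets whose intersection lies in $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Set $X_n=\Hom(F^n,H)^k$, so that $X_0$ is a point, and write $\Psi=(R,\Pi)\colon X_{n+1}\to X_n\times H$. Put $C_n^0=X_n$. Let $C_n^{j+1}\subseteq X_n$ be a dense $G_\delta$ on which the conclusion of Lemma~\ref{fibers} holds for $C=C^j_{n+1}$, and let $C_n=\bigcap_jC_n^j$. Over each point of $C_n$, the set $C_{n+1}$ is comeager in the fiber and $\Pi$ is category-preserving on this fiber.

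Let $W\subseteq H$ be symmetric and $\sigma$-syndetic, and assume that $W^{16k}$ is not a neighborhood of the identity. By Pettis' theorem, $W^{8k}$ contains no non-meager analytic set. Fix a complete compatible metric $d$ on $H$. We construct $\rho^n\in C_n$ by induction. Given $\rho^n$, consider its extensions $\rho\in X_{n+1}$ such that
\[d\big(\rho_i(\gamma,\varphi),\rho_i(\gamma,1)\big)<2^{-n}\quad\text{for all } i\leq k,\ \gamma\in F^n,\ \varphi\in F.\]
They form an open subset of the fiber, which is non-empty because it contains the extension that is trivial on the last factor. Its intersection with $C_{n+1}$ has a non-meager analytic image under $\Pi$. So it contains some $\rho^{n+1}$ with $\Pi(\rho^{n+1})\notin W^{8k}$.

For each $i$, the homomorphisms $\rho^n_i$ converge to a homomorphism $\rho_i\colon F^\NN\to H$ that extends all of them. By construction, $\rho_k(c_n)\cdots\rho_1(c_n)\notin W^{8k}$ for every $n$. This contradicts Lemma~\ref{commutator}.
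\end{proof}

\subsection{From $H$ to $G$}
Let us start with an observation. Let $W$ be a symmetric $\sigma$-syndetic subset of a Polish group, $V$ a symmetric neighborhood of the identity and $N$ a subgroup. The group is covered by countably many sets $A=gW\cap g'V$, and each satisfies $A^{-1}A\subseteq W^2\cap V^2$. It follows that $W^2\cap V^2\cap N$ is symmetric and $\sigma$-syndetic in $N$.

\begin{proof}[Proof of Theorem~\ref{main}]
Theorems~\ref{criterion} and~\ref{density}, applied to the symmetric group on three letters and a $3$-cycle, show that $H$ has the Steinhaus property. Let $n_1$ be an exponent for $H$ and let $n_2$ be one for $\Homeo_+(\cK)$, as given by \ref{line}.

We first treat $G_p$. Let $W\subseteq G_p$ be symmetric and $\sigma$-syndetic. There is a neighborhood $U$ of the identity with $U\cap H\subseteq W^{2n_1}$. Choose a symmetric neighborhood $V$ with $V^{2n_2+1}\subseteq U$. By Proposition~\ref{onto}, the image of $W^2\cap V^2$ in $\Homeo_+(\cK)$ is $\sigma$-syndetic. So every $g\in V$ close enough to the identity has the same image as some $w\in(W^2\cap V^2)^{n_2}$. Then $w^{-1}g\in U\cap H$. Thus $G_p$ has the Steinhaus property with exponent $n=2n_1+2n_2$.

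Now let $W\subseteq G$ be symmetric and $\sigma$-syndetic. There is a neighborhood $U$ of the identity in $G$ with $U\cap G_p\subseteq W^{2n}$. By \ref{effros}, the set of $g\in G$ that send $p$ into a given composant is meager. As $W$ is not meager, it contains some $w$ such that $q=wp$ is not in the composant of $p$. Choose a symmetric open neighborhood $V$ of the identity with $V^2\subseteq U$ and $V\subseteq wUw^{-1}$. Then $V\cap G_q\subseteq W^{2n+2}$.

The complement $Y$ of the composant of $q$ is a dense $G_\delta$ on which $G_q$ is transitive, by \ref{bing}. So $(V\cap G_q)p$ is open in $Y$, and the set $A=\{g\in V,\ gp\in(V\cap G_q)p\}$ is Borel and non-meager. Since $A\subseteq(V\cap G_q)(U\cap G_p)\subseteq W^{4n+2}$, Pettis' theorem shows that $W^{8n+4}$ is a neighborhood of the identity.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{ac} and~\ref{index}]
The first corollary follows from \cite[Proposition 2]{RS}, because the homeomorphism group of a compact metrizable space is separable. A subgroup of countable index is symmetric and $\sigma$-syndetic, hence open, hence equal to $G$ by \cite{Lewis84}. So $G$ acts trivially on any countable set, for example on the set of clopen subsets of a Cantor space on which it acts. Finally, any non-trivial abelian group has a non-trivial homomorphism to the countable group $\QQ/\ZZ$. Thus $G$ is perfect.
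\end{proof}

\section{Actions of finite groups}\label{sec:finite}

\subsection{Walks in stars}
A \emph{star} is a union of finitely many copies of $[0,1]$, its \emph{legs}, glued at $0$. We endow it with its path metric $d$ and take the center as base point. A \emph{graduation} of length $n\geq1$ assigns to each leg $s$ numbers $0=m_0(s)\leq\dots\leq m_n(s)=1$. Its \emph{mesh} is the largest difference $m_{j+1}(s)-m_j(s)$. We denote by $s[j]$ the segment $[0,m_j(s)]$ of the leg $s$, and by $\ell_s^j$ the loop that runs through $s[j]$ and back at constant speed.

Let $s_1,\dots,s_q$ be the legs of a graduated star $T$. Let $w^0$ be the constant path at the center, defined on a single point, and define by concatenation
\[w^{j+1}=w^j\cdot\ell^{j+1}_{s_1}\cdot w^j\cdot\ell^{j+1}_{s_2}\cdots w^j\cdot\ell^{j+1}_{s_q}\cdot w^j.\]
The \emph{Zimin walk} of $T$ is $w^n$, parametrized by $[0,1]$. It is a pointed surjection onto $T$.

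The following lemma says that several Zimin walks can be traveled simultaneously under a constraint, provided that each new loop can be followed by older ones.

\begin{lem}\label{zimin}
Let $T_1,\dots,T_k$ be stars with graduations of the same length $n$ and with Zimin walks $w_1,\dots,w_k$. Let $\Omega\subseteq T_1\times\dots\times T_k$ be open. Assume that for every $i$, every leg $s$ of $T_i$ and every $j<n$, there is a connected subset of $\Omega$ that contains the base point, whose $i$-th projection is $s[j+1]$ and whose $l$-th projection, for $l\neq i$, lies in $s_l[j]$ for some leg $s_l$ of $T_l$.

Then there are pointed surjections $\alpha_i\colon[0,1]\to[0,1]$ such that $(w_1\alpha_1,\dots,w_k\alpha_k)$ takes its values in $\Omega$.
\end{lem}

\begin{proof}
In the domain of $w_i^j$, let us call \emph{junctions} the copies of the domain of $w_i^0$. The two ends are junctions. We prove by induction on $j$ that all $k$-tuples of junctions lie in one path component of $(w_1^j\times\dots\times w_k^j)^{-1}(\Omega)$. The case $j=0$ is trivial and the case $j=n$ gives the lemma.

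The domain of $w_i^{j+1}$ is made of \emph{blocks}, the copies of the domain of $w_i^j$, separated by loops. By induction, once a block is fixed in each coordinate, all tuples of junctions of these blocks can be joined. So it suffices to move one coordinate $i$ from its block to the next one, across a loop $\ell_s^{j+1}$, while the other coordinates go from a junction to a junction of their own blocks. This is clear if the loop is constant.

Otherwise, consider the cube $s[j+1]\times\prod_{l\neq i}s_l[j]$ given by the assumption. Its intersection with $\Omega$ is relatively open, so it contains a path $\gamma$ that starts at the base point and ends with its $i$-th coordinate at the tip of $s[j+1]$. Put the coordinate $i$ at the last junction of its block. If $j\geq1$, put each coordinate $l\neq i$ at a junction of its block where a loop $\ell^j_{s_l}$ starts. If $j=0$, these coordinates do not move. Now follow $\gamma$, using the outgoing half of each loop. Then follow $\gamma$ backwards, using the returning half of $\ell_s^{j+1}$ and, for $l\neq i$, the outgoing half of $\ell_{s_l}^j$ again. The coordinate $i$ has crossed its loop and the others are back at their junctions.
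\end{proof}

From now on, $\Lambda$ is a finite group. We denote by $T_\Lambda$ the star whose legs are indexed by $\Lambda$, with the action by left translations.

\begin{lem}\label{equiv}
Assume that $\Lambda$ acts on a star $T$ by permuting the legs and preserves a graduation of mesh less than $\delta$. Let $w$ be the Zimin walk of $T$ and let $\kappa\colon[0,1]\to[0,1]$ be a pointed surjection. There are pointed surjections $\beta\colon T_\Lambda\to T$ and $f\colon T_\Lambda\to[0,1]$ such that $\beta$ is equivariant and $d(\beta,w\kappa f)<\delta$ everywhere.
\end{lem}

\begin{proof}
We apply Lemma~\ref{zimin} to copies of $T$ indexed by $\Lambda$ and to
\[\Omega=\{(\xi_\mu)\in T^\Lambda,\ d(\xi_\mu,\mu\xi_1)<\delta\text{ for all }\mu\}.\]
To check the assumption, let the coordinate $\xi_\nu$ run through $s[j+1]$. For $\mu\neq\nu$, take $\xi_\mu=\mu\nu^{-1}\xi'$, where $\xi'$ is the point of $s[j]$ closest to $\xi_\nu$. We obtain pointed surjections $\alpha_\mu$ with $d(w\alpha_\mu,\mu w\alpha_1)<\delta$.

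Fix a coordinate $\sigma$. By Lemma~\ref{lift} there are $g_\mu\in G_p$ such that $\kappa\sigma g_\mu$ is as close as we like to $\alpha_\mu\sigma$. The image of $(\sigma g_\mu)_\mu$ is then a connected subset of the relatively open set
\[\{(x_\mu)\in[0,1]^\Lambda,\ d(w\kappa x_\mu,\mu w\kappa x_1)<\delta\text{ for all }\mu\}.\]
It contains the origin and all its projections are onto. So this open set contains a pointed path $(\alpha'_\mu)_\mu$ with surjective components. On the leg $\mu$ of $T_\Lambda$, define $\beta=\mu w\kappa\alpha'_1$ and $f=\alpha'_\mu$.
\end{proof}

\begin{prop}\label{action}
There are a homomorphism $\tau\colon\Lambda\to G_p$ and a pointed surjection $P\to T_\Lambda$ that is equivariant for $\tau$.
\end{prop}

\begin{proof}
Let us recall Bing's crooked maps \cite{Bing48,Bing51}. For each $\eps>0$ there is a pointed surjection $\kappa\colon[0,1]\to[0,1]$ such that, for any $a<b$, there are $a\leq b'\leq a'\leq b$ with $|\kappa a'-\kappa a|<\eps$ and $|\kappa b'-\kappa b|<\eps$. Consequently, if two intervals meet, the image of one of them lies in the $\eps$-neighborhood of the image of the other.

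Let $\delta>0$. Apply Lemma~\ref{equiv} to $T=T_\Lambda$ with equally spaced marks and with such a map $\kappa$, where $\eps$ is small with respect to $w$ and $\delta$. We get an equivariant pointed surjection $\beta\colon T_\Lambda\to T_\Lambda$ and a map $f\colon T_\Lambda\to[0,1]$ such that:
\begin{itemize}
\item $\beta$ sends each fiber of $f$ to a set of diameter at most $2\delta$;
\item if two subcontinua of $T_\Lambda$ meet, the image under $\beta$ of one of them lies in the $3\delta$-neighborhood of the image of the other.
\end{itemize}

Choose such maps $\beta_n,f_n$ for a sequence $\delta_n$, and let $Y=\{(\xi_n)_{n\geq1},\ \xi_n=\beta_n\xi_{n+1}\}$ with the metric $\sum2^{-n}d(\xi_n,\xi'_n)$. We pick $\delta_n$ after $\beta_1,\dots,\beta_{n-1}$, so small that two points of $Y$ with $3\delta_n$-close $n$-th entries are $2^{2-n}$-close. By the first property, the maps $\xi\mapsto f_n(\xi_{n+1})$ show that $Y$ is chainable. By the second one, any two subcontinua of $Y$ that meet are nested. The first projection is onto, so $Y$ is non-degenerate. By \ref{bing}, there is a homeomorphism $Y\to P$ that sends the sequence of centers to $p$. The diagonal action of $\Lambda$ and the first projection have the required properties.
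\end{proof}

\subsection{Averaging approximate actions}
A \emph{frame} is an arbitrary map $u\colon\Lambda\to G_p$. The group $\Lambda$ acts on frames by $(\mu u)(\lambda)=u(\lambda\mu)$. For $K\in\cK$, we set
\[K_u=\bigcap_{\lambda\in\Lambda}u(\lambda)^{-1}(K)\in\cK.\]
It depends continuously on $K$, and $K_{\mu u}=K_u$.

\begin{defn}
Fix $c\in\Lambda$, $t\in G_p$, $\eta>0$ and sets of frames $\cU_1,\dots,\cU_k$. An \emph{$\eta$-cycle} in $K\in\cK$ consists of frames $u_i\in\cU_i$ and pointed maps $b_i\colon P\to K_{u_i}$ such that
\[\|u_i(c)b_i-u_{i+1}(1)b_{i+1}\|<\eta\quad\text{for }i<k,\qquad\|u_k(c)b_k-t\,u_1(1)b_1\|<\eta.\]
We call $u_i(1)b_i$ the \emph{input} and $u_i(c)b_i$ the \emph{output} at the index $i$.
\end{defn}

\begin{prop}\label{average}
Let $\cU_1,\dots,\cU_k$ be non-empty, finite and $\Lambda$-invariant. Assume that for every $K\in\cK$ and every $i$, any frame $u_i\in\cU_i$ and any pointed map $b_i\colon P\to K_{u_i}$ are part of an $\eta$-cycle in $K$. Then there are homomorphisms $\tau_1,\dots,\tau_k\colon\Lambda\to G_p$ such that:
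\begin{enumerate}[label=(\roman*)]
\item $\tau_k(c)\cdots\tau_1(c)=tq$ with $\|q-\id\|<4k\eta$;
\item for every $i$ and $x\in P$, there are $u\in\cU_i$ and $y\in P$ such that $|\tau_i(\lambda)x-u(\lambda)y|<4k\eta$ for all $\lambda\in\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Extend $t$ to a map $\RR^2\to\RR^2$. Choose $\eps\in(0,\eta/4)$ such that $|tz-tx|<\eta/2$ whenever $x\in P$ and $|z-x|\leq2\eps$. Let $\delta\leq\eps$ be given by Lemma~\ref{realize}. Choose a coordinate $\sigma$ and, for each of the finitely many values $g$ of our frames, a pointed path $\overline g$ in $\RR^2$ with $\|\overline g\sigma-g\|<\delta$.

Let $T_i$ be the star whose legs are indexed by $\cU_i$, with its natural action of $\Lambda$. We write its points $(u,s)$ and define $\zeta_i\colon T_i\to\RR^2$ by $\zeta_i(u,s)=\overline{u(1)}(s)$. Thus
\begin{equation}\label{zeta}
\big|\zeta_i\big(\lambda(u,\sigma y)\big)-u(\lambda)y\big|<\delta\qquad(u\in\cU_i,\ y\in P,\ \lambda\in\Lambda).
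\end{equation}
Choose $\delta'>0$ such that each $\zeta_i$ sends points at distance less than $\delta'$ to points at distance less than $\delta$. Choose $\{p\}=K^0\subset\dots\subset K^n=P$ in $\cK$ such that the graduations $m_j(u)=\max\sigma(K^j_u)$ have mesh less than $\delta'$. They are $\Lambda$-invariant. Let $w_i$ be the Zimin walk of $T_i$.

\emph{Step 1: traveling the walks together.} Let $\Omega\subseteq\prod T_i$ be the open set defined by
\[|\zeta_i(c\xi_i)-\zeta_{i+1}(\xi_{i+1})|<2\eta\quad\text{for }i<k,\qquad|\zeta_k(c\xi_k)-t\zeta_1(\xi_1)|<2\eta.\]
We check the assumption of Lemma~\ref{zimin}. Given $i$, $u_i\in\cU_i$ and $j<n$, take a pointed surjection $b_i\colon P\to K^{j+1}_{u_i}$ and complete it to an $\eta$-cycle in $K^{j+1}$. For $y\in P$, set
\[\xi_i=(u_i,\sigma b_iy),\qquad\xi_l=\big(u_l,\min(\sigma b_ly,\,m_j(u_l))\big)\quad\text{for }l\neq i.\]
Each $\xi_l$ is at distance less than $\delta'$ from $(u_l,\sigma b_ly)$. By \eqref{zeta}, $\zeta_l(\lambda\xi_l)$ is $2\eps$-close to $u_l(\lambda)b_ly$, so $(\xi_1,\dots,\xi_k)\in\Omega$. As $y$ varies, we obtain the required connected set. Hence there are pointed surjections $\alpha_i$ such that $(w_i\alpha_i)_i$ takes its values in $\Omega$.

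\emph{Step 2: exact actions.} Let $\tau$ be given by Proposition~\ref{action}. Composing with the maps of Lemma~\ref{equiv}, for $\kappa=\id$, we get pointed surjections $\beta_i\colon P\to T_i$ and $f_i\colon P\to[0,1]$ such that $\beta_i$ is equivariant for $\tau$ and $d(\beta_i,w_if_i)<\delta'$. The image of $\zeta_i\beta_i$ is $\delta$-close to $P$, so there is $\psi_i\in G_p$ with $\|\psi_i-\zeta_i\beta_i\|<\eps$. Put $\tau'_i(\lambda)=\psi_i\tau(\lambda)\psi_i^{-1}$. By equivariance,
\begin{equation}\label{exact}
\|\tau'_i(\lambda)\psi_i-\zeta_i\lambda\beta_i\|<\eps\qquad(\lambda\in\Lambda).
\end{equation}
By \eqref{zeta} and \eqref{exact}, the actions $\tau_i'$ satisfy (ii) with the bound $2\eps$.

\emph{Step 3: the product.} By Lemma~\ref{lift}, there is $g_i\in G_p$ with $f_ig_i$ so close to $\alpha_i\sigma$ that $d(\beta_ig_i,w_i\alpha_i\sigma)<\delta'$. Put $\phi_i=\psi_ig_i$. By \eqref{exact}, $\tau'_i(\lambda)\phi_i$ is $2\eps$-close to $\zeta_i\lambda w_i\alpha_i\sigma$. So Step~1 gives
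\[\|\tau'_i(c)\phi_i-\phi_{i+1}\|<3\eta\quad\text{for }i<k,\qquad\|\tau'_k(c)\phi_k-t\phi_1\|<3\eta.\]
In other words, there are $v_i\in G_p$ with $\|v_i-\id\|<3\eta$ and $t=v_k\tau'_k(c)\cdots v_1\tau'_1(c)$. Set $q_i=v_k\cdots v_i$ and $\tau_i=q_i\tau'_iq_i^{-1}$. Then $\|q_i-\id\|<3k\eta$ and $\tau_k(c)\cdots\tau_1(c)=tq_1^{-1}$. This proves (i), and (ii) holds because $2\eps+3k\eta<4k\eta$.
\end{proof}

\section{Bounded chains of small moves}\label{sec:moves}

To construct cycles, we need to join two nearby maps in a bounded number of very small moves. Each move is measured after composing with an auxiliary homeomorphism. The number of moves must not depend on the precision, and the chain must not leave a given element of $\cK$.

\begin{prop}\label{moves}
Let $m=641$. For every coordinate $\pi$ and all $r,\eta>0$, there are $h_1,\dots,h_m\in B(\pi,r)$ with the following property. For every $K\in\cK$ and all pointed maps $a,b\colon P\to K$ with $\|\pi a-\pi b\|\leq4r$, there are pointed maps
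\[a=a_0,\ a_1,\ \dots,\ a_m=b\colon P\to K\]
such that, for each $l$, the maps $h_la_{l-1}$ and $h_la_l$ take their values in $K$ and $\|h_la_{l-1}-h_la_l\|<\eta$.
\end{prop}

\begin{proof}
Put $N=320$, so that $m=2N+1$, and $\ell=r/4$.

\emph{Step 1: two staircases.} Let $\alpha_1\colon[0,\infty)\to[0,\infty)$ vanish on $[0,\ell]$, increase affinely from $(j-1)\ell$ to $j\ell$ on each \emph{ramp} $[j\ell,j\ell+\ell/8]$ with $j\geq1$, and be constant between ramps. Let $\alpha_2(x)=\alpha_1(\max(x-\ell/2,0))$. For $j>2$, let $\alpha_j$ be $\alpha_1$ or $\alpha_2$ according to the parity of $j$. We have
\begin{equation}\label{stair}
0<x-\alpha_j(x)\leq3r/8\qquad(x>0).
\end{equation}

We claim that if $f,f'\colon P\to[0,\infty)$ are pointed and $\|f-f'\|\leq5r$, there are pointed maps $f=f_0,\dots,f_N=f'$, pointwise between $f$ and $f'$, with $\alpha_jf_{j-1}=\alpha_jf_j$ for all $j$. By affine interpolation in $160$ steps, it suffices to do this in two steps when $\|f-f'\|\leq\ell/8$. The ramps of $\alpha_1$ are at distance $3\ell/8$ from those of $\alpha_2$. So there is $\chi\colon[0,\infty)\to[0,1]$ equal to $0$ within distance $\ell/8$ of the former and to $1$ within distance $\ell/8$ of the latter. The map $f''=f+\chi(f)(f'-f)$ satisfies $\alpha_1f''=\alpha_1f$ and $\alpha_2f''=\alpha_2f'$. This proves the claim.

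\emph{Step 2: general position.} Choose an $\eta$-fine coordinate $\sigma$ and a pointed piecewise affine map $\phi\colon[0,1]\to[0,\infty)$ with $\|\phi\sigma-\pi\|<r/8$. Let $C$ be the set of values of $\phi$ at the vertices of its subdivision, the vertex $1$ included and the vertex $0$ excluded. After a small perturbation, these values are distinct and positive, none is a multiple of $\ell$, and $\alpha_j(C)\cap C=\emptyset$ for all $j$. Indeed, if we choose them one at a time, each has to avoid a finite set. Choose $\delta>0$ such that
\[|\sigma x-\sigma y|\leq2\delta\implies|x-y|<\eta,\qquad|x-y|\leq\delta\implies|\phi x-\phi y|<r/8.\]

Consider $D_j=\{(x,y)\in[0,1]^2,\ \alpha_j\phi(x)=\phi(y)\}$ and a point $(x,y)\in D_j$. If $\phi(y)\notin C$, then $\phi$ maps a neighborhood of $y$ homeomorphically onto a neighborhood of $\phi(y)$ in $[0,\infty)$. So $D_j$ is locally a graph over the first coordinate. If $\phi(y)\in C$, general position shows that $\alpha_j\phi$ is a local homeomorphism at $x$. So $D_j$ is locally a graph over the second coordinate. Therefore $D_j$ is a compact $1$-manifold and $(0,0)$ is a boundary point. Its component $M_j$ is an arc with an end at $(0,0)$, and it is open in $D_j$.

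\emph{Step 3: the homeomorphisms.} Let $\mu_j$ be the pointed path that runs injectively through $M_j$, comes back, and then follows the diagonal up to $(1,1)$. Both of its components are onto. By Lemma~\ref{lift}, there are $g,g'\in G_p$ such that $(\sigma g,\sigma g')$ is $\delta/2$-close to $\mu_j\sigma$, for the maximum norm on the square. With $g_j=g'g^{-1}$ and $\nu_j=\sigma g^{-1}$, we get
\begin{equation}\label{graph}
\|(\sigma,\sigma g_j)-\mu_j\nu_j\|<\delta/2.
\end{equation}
Along $\mu_j$ we have $|\phi(x)-\phi(y)|\leq3r/8$ by \eqref{stair}. Hence $\|\pi g_j-\pi\|<3r/8+4\cdot r/8<r$. We set $h_{2j}=g_j$ for $1\leq j\leq N$, and $h_l=\id$ for odd $l$.

\emph{Step 4: the chain.} Let $K,a,b$ be as in the statement and let $\lambda=\max_K\sigma$. If $\lambda\leq\delta$, take $a_1,\dots,a_{m-1}$ constant equal to $p$. Assume now $\lambda>\delta$ and put
\[I=[0,\lambda-\delta],\qquad x_0=\max(\sigma a-\delta,0),\qquad x_N=\max(\sigma b-\delta,0).\]
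The maps $x_0,x_N\colon P\to I$ are pointed and $\|\phi x_0-\phi x_N\|\leq5r$. Let $f_0=\phi x_0,\dots,f_N=\phi x_N$ be given by Step~1. The maps $f_j$ and $\alpha_jf_j$ take their values in $\phi(I)$. Apply Lemma~\ref{lift} to the composition of $\phi$ with a pointed surjection $P\to I$. We get pointed maps $x_j\colon P\to I$ for $0<j<N$, and $y_j\colon P\to I$ for $1\leq j\leq N$, with $\phi x_j$ and $\phi y_j$ as close as we like to $f_j$ and $\alpha_jf_j$ respectively.

Since $\alpha_jf_{j-1}=\alpha_jf_j$, both $(x_{j-1},y_j)$ and $(x_j,y_j)$ satisfy the equation of $D_j$ up to an arbitrarily small error. Their images are connected and contain $(0,0)$, so they lie in an arbitrarily small neighborhood of $M_j$. An arc is a neighborhood retract. So these two maps are as close as we like to $\mu_j\xi$ and $\mu_j\xi'$, for some pointed $\xi,\xi'\colon P\to[0,1]$. By Lemma~\ref{lift}, we can approximate $\xi$ and $\xi'$ by $\nu_ja_{2j-1}$ and $\nu_ja_{2j}$, where $a_{2j-1},a_{2j}\colon P\to P$ are pointed. With \eqref{graph}, we obtain
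\[\|(\sigma a_{2j-1},\sigma g_ja_{2j-1})-(x_{j-1},y_j)\|<\delta,\qquad\|(\sigma a_{2j},\sigma g_ja_{2j})-(x_j,y_j)\|<\delta.\]
All the maps $x_j,y_j$ are bounded by $\lambda-\delta$. By \eqref{level}, the maps $a_{2j-1}$, $a_{2j}$, $g_ja_{2j-1}$ and $g_ja_{2j}$ take their values in $K$. Finally, with $a_0=a$ and $a_m=b$, we have $\|\sigma h_la_{l-1}-\sigma h_la_l\|\leq2\delta$ for every $l$. The choice of $\delta$ concludes the proof.
\end{proof}

\section{Products of elements of finite order}\label{sec:density}

We can now prove Theorem~\ref{density}. Proposition~\ref{moves} is used twice. The first application places the $k$ actions with respect to each other, once and for all. The second one depends on the precision we are aiming at.

\begin{proof}[Proof of Theorem~\ref{density}]
Let $k=4m^2$. We cut $\{1,\dots,k\}$ into two \emph{halves}, and each half into $m$ consecutive \emph{packets} of $2m$ indices. Let $l(i)\in\{1,\dots,m\}$ be the rank of the packet of $i$ in its half. Put $\Lambda=\Gamma\times F$. Fix $(\rho_i)\in\Hom(\Lambda,H)^k$ and $\eps>0$, and let
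\[O=\{(\tau_i)\in\Hom(\Lambda,H)^k,\ \|\tau_i(\lambda)-\rho_i(\lambda)\|<\eps\text{ for all }i,\lambda\}.\]
We have to show that $\Psi(O)$ is somewhere dense.

\emph{Step 1: a small conjugation.} Let $y_0=\id$, $y_i=\rho_i(c)y_{i-1}$ and $\tilde\rho_i=y_{i-1}^{-1}\rho_iy_{i-1}$. Given $h_1,\dots,h_m\in G_p$, define recursively
\[z_0=\id,\qquad s_i=z_{i-1}h_{l(i)}^{-1},\qquad z_i=s_i\tilde\rho_i(c)s_i^{-1}z_{i-1}.\]
Each $z_i$ lies in $H$. For every $e\in G_p$ we have
\begin{equation}\label{transport}
s_i\tilde\rho_i(c)e\,s_i^{-1}=z_i\,h_{l(i)}^{-1}\,e\,h_{l(i)}\,z_{i-1}^{-1}.
\end{equation}
If all the $h_l$ are trivial then $s_i=y_{i-1}$. By continuity, there is $B=B(\pi,r)$ such that, whenever $h_1,\dots,h_m\in B$,
\begin{equation}\label{inO}
\|s_i\tilde\rho_i(\lambda)e\,s_i^{-1}-\rho_i(\lambda)\|<\eps/2\qquad(i\leq k,\ \lambda\in\Lambda,\ e\in B).
\end{equation}

For $\theta\in\Hom(\Gamma,H)$ and $e\in G_p$, consider the frame
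\[v_i^{\theta,e}(\gamma,\varphi)=\begin{cases}\theta(\gamma)\tilde\rho_i(\varphi)&\text{if }\varphi\neq c,\\ \theta(\gamma)\tilde\rho_i(c)\,e&\text{if }\varphi=c.\end{cases}\]
It equals $\tilde\rho_i$ when $\theta=\tilde\rho_i|_\Gamma$ and $e=\id$. So there are open neighborhoods $N_i$ of $\tilde\rho_i|_\Gamma$ and a set $B'=B(\pi',r')$ such that
\begin{equation}\label{edges}
v_i^{\theta,e}(\lambda\mu)\,v_i^{\theta,e}(\mu)^{-1}\in\tilde\rho_i(\lambda)B\qquad(\theta\in N_i,\ e\in B',\ \lambda,\mu\in\Lambda).
\end{equation}
None of this depends on the $h_l$. Choose $\eta_1>0$ such that $|x-y|<\eta_1$ implies $|\pi'x-\pi'y|\leq4r'$. Now fix $h_1,\dots,h_m\in B$ as given by Proposition~\ref{moves} for $(\pi,r,\eta_1)$.

We claim that the closure of $\Psi(O)$ contains the non-empty open set of all pairs $((\rho'_i),t)$ in $\Hom(\Gamma,H)^k\times H$ such that
\[\theta_i:=s_i^{-1}\rho'_is_i\in N_i\quad\text{for all }i,\qquad g:=z_k^{-1}t\in B.\]
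Fix such a pair and let $\eta>0$.

\emph{Step 2: the frames.} Choose $\eta_2>0$ such that all the maps $z_ih_l^{-1}$ send points at distance less than $\eta_2$ to points at distance less than $\eta$. Let $h'_1,\dots,h'_m\in B'$ be given by Proposition~\ref{moves} for $(\pi',r',\eta_2)$. To the $2m$ indices $i$ of each packet, assign in order the elements
\[e_i=h'_1,\ h_1'^{-1},\ \dots,\ h'_m,\ h_m'^{-1}\in B'.\]
Put $u_i^e=s_iv_i^{\theta_i,e}s_i^{-1}$, and let $\cU_i$ be the union of the $\Lambda$-orbits of $u_i^{\id}$ and $u_i^{e_i}$. We record three facts.
\begin{enumerate}[label=(\alph*)]
\item\label{fa} We have $u_i^e(1)=\id$, and $u_i^e(c)$ is the element \eqref{transport}. Since finite subgroups of $G_p$ lie in $H$, we have $K_{u_i^e}=K\cap u_i^e(c)^{-1}(K)$ for all $K\in\cK$.
\item\label{fb} For $u\in\cU_i$ and $\lambda\in\Lambda$, we have $u(\lambda)u(1)^{-1}=s_i\tilde\rho_i(\lambda)e\,s_i^{-1}$ for some $e\in B$, by \eqref{edges}.
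\item\label{fc} For $u\in\cU_i$ and $\gamma\in\Gamma$, we have $u(\gamma)u(1)^{-1}=\rho'_i(\gamma)$.
\end{enumerate}

\emph{Step 3: the cycles.} Let us check the assumption of Proposition~\ref{average}. Fix $K\in\cK$ and recall that $g$ and the $z_i$ preserve $K$. Let $a,a'\colon P\to K$ be pointed. We say that $a$ is \emph{joined} to $a'$ across the indices $i,\dots,j$ if there are $u_n\in\cU_n$ and pointed maps $b_n\colon P\to K_{u_n}$, for $i\leq n\leq j$, with the following properties: the input at $i$ is $z_{i-1}a$, the output at $j$ is $z_ja'$, and the output at each $n<j$ is at distance less than $\eta$ from the input at $n+1$. Such data can be concatenated. We make three observations.

First, $a$ is joined to itself across any interval of indices. Take $u_n=u_n^{\id}$ and $b_n=z_{n-1}a$.

Second, if $\|h_la-h_la'\|<\eta_1$ then $a$ is joined to $a'$ across a packet of rank $l$. Indeed, the defining property of $h'_1,\dots,h'_m$, applied to $h_lK\in\cK$, gives a chain $h_la=d_0,\dots,d_m=h_la'$. Let $n$ and $n+1$ be the indices of the packet with $e_n=h'_j$ and $e_{n+1}=h_j'^{-1}$. Take the frames $u_n^{e_n}$ and $u_{n+1}^{e_{n+1}}$, and
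\[b_n=z_{n-1}h_l^{-1}d_{j-1},\qquad b_{n+1}=z_nh_l^{-1}h'_jd_j.\]
By \ref{fa}, the outputs at $n$ and $n+1$ are $z_nh_l^{-1}h'_jd_{j-1}$ and $z_{n+1}h_l^{-1}d_j$. The first one is at distance less than $\eta$ from $b_{n+1}$, by the choice of $\eta_2$. All these inputs and outputs take their values in $K$, so $b_n$ and $b_{n+1}$ have the required ranges.

Third, if $\|\pi a-\pi a'\|\leq4r$ then $a$ is joined to $a'$ across either half. This follows from the defining property of $h_1,\dots,h_m$ and from the second observation.

Now let $u\in\cU_i$ and let $b\colon P\to K_u$ be pointed. The maps $a=z_{i-1}^{-1}u(1)b$ and $a'=z_i^{-1}u(c)b$ take their values in $K$, and $(u,b)$ joins $a$ to $a'$ across the single index $i$. By \ref{fb} and \eqref{transport}, we have $a'=h_{l(i)}^{-1}e\,h_{l(i)}a$ for some $e\in B$. So $\|\pi a-\pi a'\|<3r$. By the first observation, $a$ is joined to $a'$ across the half that contains $i$, using $(u,b)$ at the index $i$.

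If this is the first half, we join $a'$ to $ga$ across the second half. This is possible because $\|\pi a'-\pi ga\|<4r$. The input at $1$ is $a$ and the output at $k$ is $z_kga=ta$. If it is the second half, we similarly join $g^{-1}a'$ to $a$ across the first half. The input at $1$ is then $g^{-1}a'$ and the output at $k$ is $z_ka'=tg^{-1}a'$. In both cases, $(u,b)$ is part of an $\eta$-cycle in $K$.

\emph{Step 4: conclusion.} Let $\tau_1,\dots,\tau_k$ be given by Proposition~\ref{average}. Their images are finite subgroups of $G_p$, so they lie in $H$. By (ii), for every $x\in P$ there are $u\in\cU_i$ and $x'\in P$ such that
\[|x-x'|<4k\eta\quad\text{and}\quad|\tau_i(\lambda)x-u(\lambda)u(1)^{-1}x'|<4k\eta\quad\text{for all }\lambda\in\Lambda.\]
Let $\eta$ tend to $0$. By \ref{fb}, \eqref{inO} and the uniform continuity of $\rho_i(\lambda)$, the tuple $(\tau_i)$ eventually lies in $O$. By \ref{fc}, $\tau_i|_\Gamma$ tends to $\rho'_i$. By (i), $\tau_k(c)\cdots\tau_1(c)$ tends to $t$. This proves the claim, and the theorem.
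\end{proof}

\begin{rem}
Take $\Gamma$ trivial and $F$ cyclic of order $n\geq2$. Theorem~\ref{density} and Pettis' theorem show that every element of $H$ close enough to the identity is a product of $2k$ homeomorphisms of order dividing $n$.
\end{rem}

\begin{rem}
The group of the universal Wa\.zewski dendrite has a comeager conjugacy class, and the proof of its Steinhaus property in \cite{Duc} uses such classes in point stabilizers. The group $G$ has a dense conjugacy class \cite{BM}. We do not know whether it has a comeager one.
\end{rem}

\end{document}
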